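# Siegel–Veech moments of pillowcase covers and large genus asymptotics of odd strata

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goujard and Möller proved that counts of pillowcase covers with one Siegel–Veech weight are quasimodular. We extend this to arbitrary ramification and to products of weights. For strata of quadratic differentials whose singularities all have odd order, we compute the leading growth of these forms in closed form. We deduce, for all such strata, the large genus conjectures of Aggarwal, Delecroix, Goujard, Zograf and Zorich on volumes and area Siegel–Veech constants.

## 1. Introduction

### 1.1 Setting

The pillow is $(\mathbb C/\mathbb Z[i])/\pm1$. A *profile* $\Pi$ consists of lists $\nu^1,\dots,\nu^4$ of positive integers different from 2, one list for each corner, and lists $\mu^1,\dots,\mu^r$ of integers $\ge2$. We assume that not all the lists are empty. A *cover* of degree $D$ is a solution in $\mathfrak S_D$ of
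$$\mathsf a_1\mathsf a_4\gamma_1\cdots\gamma_r=\mathsf a_2\mathsf a_3,$$
where $\mathsf a_j$ has type $(\nu^j,2,\dots,2)$, $\gamma_i$ has type $(\mu^i,1,\dots,1)$, and the listed cycles are labelled.

A corner part $k$ has weight $k/2$ if it is odd and $k/2+1$ if it is even. A part $k$ of $\mu^i$ has weight $k+1$. Let $\operatorname{wt}\Pi$ be the total weight.

Put $\sigma_i=\mathsf a_1\mathsf a_4\gamma_1\cdots\gamma_i$, and let $S_p(\sigma)$ be the sum of the $p$-th powers of the cycle lengths of $\sigma$. With $Q=e^{\pi i\tau}$ and $0\le i_j\le r$, consider
$$\sum_D\frac{Q^D}{D!}\sum_{\text{transitive covers}}\ \prod_{j=1}^eS_{p_j}(\sigma_{i_j}).\tag{1}$$

An *odd stratum* is $\mathcal Q_\nu=\mathcal Q(\nu_1-2,\dots,\nu_n-2)$ with all $\nu_i$ odd and positive. Its dimension is $d=|\nu|/2=2g-2+n$, which is even. Let $n_1$ be the number of simple poles, that is, of parts $\nu_i=1$.

For such $\nu$, take $\nu^1=\nu$ and all other lists empty. Let $N_\nu=\sum N_DQ^D$ and $C_\nu=\sum C_DQ^D$ be the series (1) with weights $1$ and $S_{-1}(\sigma_0)$. These covers are the square-tiled surfaces in $\mathcal Q_\nu$ with $D/2$ squares, and $\frac12S_{-1}(\sigma_0)$ is the sum of height/circumference over the horizontal cylinders. It is known that
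$$\operatorname{Vol}\mathcal Q_\nu=2d\,4^d\lim_{M\to\infty}M^{-d}\sum_{D\le M}N_D,\qquad c_{\rm area}(\mathcal Q_\nu)=\frac3{2\pi^2}\lim_{M\to\infty}\frac{\sum_{D\le M}C_D}{\sum_{D\le M}N_D};\tag{2}$$
see [G2] and [GM, §8.1, §9.3], following [EKZ, CMZ]. Volumes are normalized as in [AEZ, ADGZZ]. For a disconnected stratum, $c_{\rm area}$ is the volume-weighted average over components.

### 1.2 Previous results

Suppose that $\nu^2,\nu^3,\nu^4$ are empty, $\nu^1$ has odd parts and each $\mu^i$ is one cycle. Eskin and Okounkov [EO] proved that (1) is quasimodular for $e=0$. Goujard and Möller [GM] proved this for $e=1$, after summing over $i_1$. Engel [E] allowed arbitrary ramification at the corners when $e=0$.

Goujard and Möller ask for more efficient ways to compute (2). Closed formulas are known in genus 0 [AEZ] and for some families in genus 1 [CMS, RZ]. Volumes of odd strata have been expressed through intersection numbers and sums over graphs [CMS, DGY, MP].

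Conjectures 1 and 2 of [ADGZZ] concern strata with at most $\log g$ poles. They assert that, uniformly as $g\to\infty$, the volume is asymptotic to $\frac4\pi\prod 2^{\nu_i}/\nu_i$, and that $c_{\rm area}\to\frac14$ on non-hyperelliptic components. Aggarwal [A] proved these asymptotics for principal strata (all $\nu_i\in\{1,3\}$) with few poles. In October 2026, Rafi and Zorich [RZ] described the volume conjecture for general strata as wide open.

### 1.3 New results

**Theorem 1.** *Let $\Pi$ be any profile. Let $p_1,\dots,p_e\ge-1$ be odd, with at most one equal to $-1$. For all $i_1,\dots,i_e$, the series (1) is quasimodular for $\Gamma(2)$ of mixed weight at most $\operatorname{wt}\Pi+\sum(p_j+1)$. If $|\nu^1|$ is even, it is quasimodular for $\Gamma_0(2)$. Quasimodularity can fail when two of the $p_j$ equal $-1$.*

This contains both main theorems of [GM].

To state the closed formula, let $s,\theta$ be formal parameters and let $(x)_k$ denote the rising factorial. Define $w_l$, $f_k$, $T$ and the matrix $A=(A_{ab})_{a,b\ge0}$ by
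$$\frac{\pi z/2}{\sin(\pi z/2)}\,e^{\theta z^2/2}=1+\sum_{l\ge2}\frac{w_l\,z^l}{(l-1)!},\qquad f_k(x)=x^k\exp\Big(-\frac k2\sum_{l\ge2} w_lx^{-2l}\Big),$$
$$T(u,v)=\frac{\frac\pi2e^{s(u+v)}}{\sin\frac\pi2(u+v)}\sqrt{\frac{v\tan(\pi u/2)}{u\tan(\pi v/2)}}-\frac1{u+v},\qquad A_{ab}=(\tfrac12)_{a+1}(\tfrac12)_b\,[u^av^b]T.$$
Let $F_k$ be the polynomial part of $f_k$. For nonempty $I\subset\{1,\dots,n\}$ put
$$(G_I)_{ba}=[x^{2a+1}y^{2b}]\ \frac1{x+y}\prod_{i\in I}\big(F_{\nu_i}(x)+F_{\nu_i}(y)\big).$$
Summing over ordered partitions of $\{1,\dots,n\}$ into nonempty sets, define
$$X_\nu=\mathbf 1_{n=2}\sum_{k>0}k\,[x^k]f_{\nu_1}\,[x^{-k}]f_{\nu_2}+\sum_{m\ge1}\frac{(-1)^{m-1}}m\sum_{(I_1,\dots,I_m)}\operatorname{tr}(AG_{I_1}\cdots AG_{I_m}),\tag{3}$$
$$Y_\nu=\partial_\theta X_\nu+\partial_s^2X_\nu+\frac14\sum_{(I,J)}\partial_sX_{\nu_I}\,\partial_sX_{\nu_J}.$$
Here $\nu_I$ is the sublist indexed by $I$. All these sums are finite.

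**Theorem 2.** *Evaluate $X_\nu$ and $Y_\nu$ at $s=\theta=0$. For $Q=e^{-h}$ and $h\downarrow0$,*
$$h^dN_\nu\to\frac{X_\nu}{\prod\nu_i},\qquad h^dC_\nu\to\frac{\pi^2}6\,\frac{Y_\nu}{\prod\nu_i}.$$
*Consequently every nonempty odd stratum satisfies*
$$\operatorname{Vol}\mathcal Q_\nu=\frac{2X_\nu}{(d-1)!}\prod_i\frac{2^{\nu_i}}{\nu_i},\qquad c_{\rm area}(\mathcal Q_\nu)=\frac{Y_\nu}{4X_\nu}.$$

For example, $w_2=\pi^2/24$, $w_4=7\pi^4/960$, $A_{10}=\pi^2/16$ and $A_{30}=21\pi^4/512$. For $\nu=(1,7)$,
$$X_\nu=-\tfrac72w_4+\tfrac{49}8w_2^2+A_{30}-\tfrac72w_2A_{10}=\tfrac{49}{2880}\pi^4,\qquad Y_\nu=\tfrac7{48}\pi^2.$$
This gives the known values $\operatorname{Vol}\mathcal Q(5,-1)=28\pi^4/135$ and $c_{\rm area}=15/(7\pi^2)$.

**Theorem 3.** *Fix $\beta<\frac12$. As $g\to\infty$, uniformly over all odd strata of genus $g$ with $n_1\le g^\beta$,*
$$\operatorname{Vol}\mathcal Q_\nu=\frac4\pi\prod_i\frac{2^{\nu_i}}{\nu_i}\Big(1+O\Big(\frac{1+n_1^2}g\Big)\Big),\qquad c_{\rm area}(\mathcal Q_\nu)=\frac14+O\Big(\frac{1+n_1^2}g\Big).$$
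*The same estimates hold for the non-hyperelliptic component.*

This proves Conjectures 1 and 2 of [ADGZZ] for all odd strata, with an error term and with more poles than conjectured. Theorems 2 and 3 do not cover strata with zeros of even order.

## 2. The corner vectors

We work in the completed ring of symmetric functions, with the Schur functions $v_\lambda$ as orthonormal basis. Let $\alpha_{-\ell}$ be multiplication by the $\ell$-th power sum, and let $\alpha_\ell$ be its adjoint. Functions of $\lambda$ act diagonally. For $k\ge1$ put
$$P_k=\sum_i\Big[(\lambda_i-i+\tfrac12)^k-(\tfrac12-i)^k\Big],$$
$$\bar P_k=\sum_i\Big[(-1)^{\lambda_i-i+1}(\lambda_i-i+\tfrac12)^k-(-1)^{1-i}(\tfrac12-i)^k\Big].$$
These have weights $k+1$ and $k$. With $\varsigma(z)=2\sinh(z/2)$, the standard vertex operator formula (see [GM, §3.1]) reads
$$1+\varsigma(z)\sum_kP_k\frac{z^k}{k!}=[y^0]:\exp\sum_{\ell\ne0}\frac{\varsigma(\ell z)}\ell y^\ell\alpha_{-\ell}:\ .\tag{4}$$
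So $P_k$ is the constant term of a normally ordered polynomial of weight $\le k+1$ in the fields $J_j(y)=\sum_{\ell\neq0}\ell^{j-1}y^\ell\alpha_{-\ell}$, where $J_j$ has weight $j$.

Identify class functions on $\mathfrak S_D$ with symmetric functions by the characteristic map. Weighting by $S_p(\sigma)$ becomes the operator $S_p=\sum_{\ell>0}\ell^{p-1}\alpha_{-\ell}\alpha_\ell$. Multiplication by the class of type $(\mu,1,\dots,1)$ becomes a polynomial in the $P_k$ of weight $\le\sum(\mu_i+1)$ [KO].

Let $B_{\nu,\nu'}$ be the vector that counts factorizations into two labelled permutations of types $(\nu,2,\dots,2)$ and $(\nu',2,\dots,2)$. By Frobenius's formula,
$$B_{\nu,\nu'}=\sum_\lambda\frac{|\lambda|!}{\dim\lambda}\,\frac{e_\nu(\lambda)e_{\nu'}(\lambda)}{\prod\nu_i\prod\nu'_i}\,v_\lambda,\qquad e_\nu(\lambda)=\langle e^{\alpha_{-2}/2}1,\ \alpha_{\nu_1}\cdots\alpha_{\nu_n}v_\lambda\rangle.\tag{5}$$
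A transitive pair of fixed-point-free involutions on $2\ell$ points is unique up to isomorphism. It has $2\ell$ automorphisms and product of type $(\ell,\ell)$. Hence, as in [GM, §7.1] (where this form is credited to Zvonkine),
$$B:=B_{\emptyset,\emptyset}=\exp\Big(\sum_{\ell>0}\frac{\alpha_{-\ell}^2}{2\ell}\Big)1.$$

Take $N$ large and even. The *beads* of $\lambda$ are $x_i=\lambda_i+N-i$ for $1\le i\le N$, and the *colour* of $x$ is $\delta(x)=(-1)^x$. Let $M_\delta(y)=\prod(y-x_i)$, the product being over beads of colour $\delta$. Define the *charge* $c$ by $\deg M_\delta=N/2+\delta c$, and put $\kappa(c)=2c^2-c$. Let $M^\emptyset_\delta$ belong to the empty partition. With $y=z+N-\frac12$,
$$\frac{M_\delta(y)}{M^\emptyset_\delta(y)}=z^{\delta c}\exp\Big(-\sum_k\frac{P_k-\delta\bar P_k}{2k}z^{-k}\Big).\tag{6}$$

Let $x^\flat=2^{\lfloor x/2\rfloor}\lfloor x/2\rfloor!$. Let $\omega(x,y)$ be $x-y$ if the colours agree and $\delta(x)$ otherwise. The function
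$$W=\prod_{i<j}\omega(x_i,x_j)\Big/\prod_ix_i^\flat$$
is antisymmetric. With $\varpi(x)=\big((x-1)!!/x!!\big)^{\delta(x)}$, the hook formula gives
$$b(\lambda):=\frac{|\lambda|!}{\dim\lambda}W^2=\prod_i\varpi(x_i)\prod_{i<j}(x_i-x_j)^{\delta(x_i)\delta(x_j)}.\tag{7}$$
This is the product of the odd hook lengths divided by the product of the even ones (compare [R, E]), so it is independent of $N$. Put $B_c=\sum b(\lambda)v_\lambda$, summed over $\lambda$ of charge $c$.

Series in $z_1,\dots,z_n$ are expanded in $|z_1|\gg\dots\gg|z_n|\gg1$. Each $z_j$ has weight 1, and $\operatorname{Res}$ is the coefficient of $(z_1\cdots z_n)^{-1}$. Put
$$H(z)=\exp\sum_k\frac{\bar P_k}kz^{-k},\qquad\Psi(z)=z^{-1/2}H(z),\qquad w(z)=z\exp\Big(-\sum_kP_kz^{-k-1}\Big).$$

The first part of the next lemma goes back to [EO] for $c=0$; other charges are studied in [E]. We need the explicit form (8), and obtain it by adapting Frobenius's residue formula for characters.

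**Lemma 1.** *There are polynomials $g_{\nu,c}$ in the $P_k,\bar P_k$, of weight $\le\operatorname{wt}\nu-\kappa(c)/2$, with $g_{\emptyset,c}=\mathbf 1_{c=0}$ and*
$$\textstyle\prod\nu_i\prod\nu_i'\cdot B_{\nu,\nu'}=\sum_cg_{\nu,c}\,g_{\nu',c}\,B_c.$$
*In particular $B=B_0$. If $\nu$ consists of an even number $n$ of odd parts, the part of $g_{\nu,0}$ of weight $|\nu|/2$ is*
$$\sum_{\delta\in\{\pm1\}^n,\ \sum\delta_j=0}\operatorname{Res}\ \prod_jw(z_j)^{\nu_j/2}\Psi(z_j)^{\delta_j}\prod_{i<j}(z_i-z_j)^{2\delta_i\delta_j}.\tag{8}$$

*Proof.* The Jacobi–Trudi determinant for $e_\emptyset(\lambda)$ splits by colour into two Vandermonde blocks. It vanishes unless $c=0$, and then equals $\pm W$, with a sign depending only on $N$.

The operator $\alpha_k$ sums over moves $x\mapsto x-k$ of one bead. If the bead has colour $\delta$, the move multiplies $W$ by
$$-\delta(-1)^{\deg M_+}\frac{x^\flat}{(x-k)^\flat}\frac{M_{-\delta}(x-k)}{M'_\delta(x)}\quad(k\text{ odd}),\qquad-\frac1k\frac{x^\flat}{(x-k)^\flat}\frac{M_\delta(x-k)}{M'_\delta(x)}\quad(k\text{ even}).$$
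For fixed colour, $x^\flat/(x-k)^\flat$ is a polynomial in $x$. Both multipliers vanish when $x-k$ is negative or occupied. So the sum over beads of colour $\delta$ of the multiplier times any polynomial in $x$ is obtained by replacing $M'_\delta$ with $M_\delta$ and taking the coefficient of $x^{-1}$ at infinity.

Perform the moves in the order $\nu_n,\dots,\nu_1$, with colours $\delta_j$. The final charge is zero exactly when $\sum_{\nu_j\text{ odd}}\delta_j=c$. Summing first over the last move, and so on, gives $e_\nu=\pm Wg_{\nu,c}$. Here $g_{\nu,c}$ is a sum over colours of residues of products of constants and the following factors.

* The ratios (6) for the original partition. For a move by $k=\nu_j$ they contribute weight $\le-2c\delta_j$ if $k$ is odd, and weight $\le0$ if $k$ is even. This uses that $(z-k)^{-i}-z^{-i}$ has weight $\le-i-1$.
* The factors $x^\flat/(x-k)^\flat$ and $M^\emptyset$. They telescope to a monic polynomial in $z_j$, independent of $N$. Its degree is $(k+\delta_j)/2$ for odd $k$ and $k/2$ for even $k$.
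* For $i<j$, a factor recording how move $j$ changed $M_\pm$. If both moves are odd, it is $(z_i-z_j)(z_i-z_j-\nu_i+\nu_j)$ for equal colours, and $(z_i-z_j-\nu_i)^{-1}(z_i-z_j+\nu_j)^{-1}$ for opposite colours. If either move is even, it has degree 0.

Taking residues adds $n$ to the weight. If $n'$ parts are odd, the total weight is at most
$$\tfrac{|\nu|}2+\tfrac c2-2c^2+(c^2-n')+n=\operatorname{wt}\nu-\tfrac{\kappa(c)}2.$$

Now let $c=0$ and let all parts be odd. The signs multiply to $+1$, because $\prod\delta_j=(-1)^{n/2}$ and the parity of $\deg M_+$ alternates. By (6), the first two factors have top-weight part $w(z_j)^{\nu_j/2}\Psi(z_j)^{-\delta_j}$. Replacing $\delta$ by $-\delta$ gives (8). ∎

For odd $k\ge1$ and $\epsilon=\pm1$, give $a_k^\epsilon=\sum_{\ell>0}\epsilon^\ell\ell^{k-1}\alpha_{-\ell}$ weight $k$. Put $\Phi(\xi)=\sum_{\ell>0}(\xi^\ell-\xi^{-\ell})\alpha_{-\ell}/\ell$. Then
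$$\Phi(\epsilon e^{-u})=-2\sum_{k\text{ odd}}a^\epsilon_ku^k/k!$$
has weight 0 if $u$ has weight $-1$.

Let $\mathcal L$ act termwise by $u_j^k\mapsto z_j^{-k-1}/\Gamma(-k)$, on series expanded in $|u_1|\ll\dots\ll|u_n|\ll1$. Let $\varpi_\delta(z)=\sqrt{2/\pi}\,z^{-\delta/2}(1+O(1/z))$ be the Stirling expansion of $\varpi(m)$, for $m$ of colour $\delta$ and $z=m+\frac12$.

The following identity is our main tool. It is an explicit version, valid for every charge, of the quasi-polynomiality theorem in [GM, §7].

**Lemma 2.** *Let $n$ be even and $\sum\delta_j=-2c$. With $\xi_j=\epsilon_je^{-u_j}$,*
$$\prod_{i<j}(z_i-z_j)^{\delta_i\delta_j}\prod_j\varpi_{\delta_j}(z_j)\big(z_j^{2c}H(z_j)\big)^{\delta_j}B_c=\mathcal L\sum_{\epsilon\in\{\pm1\}^n}\prod_j\frac{\epsilon_j^{(1-\delta_j)/2}e^{\Phi(\xi_j)}}{\sqrt{2\sinh u_j}}\prod_{i<j}\frac{\xi_i-\xi_j}{1-\xi_i\xi_j}\,B.\tag{9}$$
*Consequently, if $f$ is a polynomial in the $\bar P_j$ of weight $\le k$, then $fB_c=RB$ for a polynomial $R$ in the $a_j^\pm$ of weight $\le k+\kappa(c)$.*

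*Proof.* Fix $\lambda$ of charge $c$. Add beads $m_j+N$ of colours $\delta_j$, with $m_1>\dots>m_n\ge\lambda_1$. The resulting partition $\tilde\lambda$ has charge 0, so $\langle v_{\tilde\lambda},B\rangle=b(\tilde\lambda)$. For $y=m+N$ of colour $\delta$ we have $\varpi(y)\big(M_+^\emptyset(y)/M_-^\emptyset(y)\big)^\delta=\varpi(m)$. Therefore (6) and (7) give, with $z_j=m_j+\frac12$,
$$b(\tilde\lambda)=b(\lambda)\prod_{i<j}(z_i-z_j)^{\delta_i\delta_j}\prod_j\varpi(m_j)\big(z_j^{2c}H(z_j)\big)^{\delta_j}.$$

On the other hand, $B=\prod_{i,j}(1-y_iy_j)^{-1/2}$ as a symmetric function of variables $y_i$. Adjoin variables $\xi_1,\dots,\xi_n$, multiply by the Vandermonde determinant and extract a coefficient. This gives
$$\langle v_{\tilde\lambda},B\rangle=[\xi_1^{m_1}\cdots\xi_n^{m_n}]\ \prod_j(1-\xi_j^2)^{-1/2}\prod_{i<j}\frac{\xi_i-\xi_j}{1-\xi_i\xi_j}\ \Big\langle v_\lambda,\prod_je^{\Phi(\xi_j)}B\Big\rangle.$$
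The last factor is a Laurent polynomial.

Suppose $\varphi(\xi)$ is $(1-\xi^2)^{-1/2}$ times a rational function with poles only at $0,\pm1,\infty$. Hankel contours around $\pm1$ and Watson's lemma give the full asymptotic expansion
$$[\xi^m]\varphi\sim\sum_{\epsilon=\pm1}\epsilon^m\,\mathcal L\big(e^{-u/2}\varphi(\epsilon e^{-u})\big),\qquad z=m+\tfrac12.$$
Apply this as $m_1\to\infty$ within its colour, with the other $m_j$ fixed. Then apply it to each coefficient as $m_2\to\infty$, and so on. Each step creates new poles only at $\xi_j=\pm1$, so the hypothesis persists. Uniqueness of asymptotic expansions gives the $v_\lambda$-component of (9).

The operator on the right of (9) has weight $\le-n/2$. The scalar series on the left is invertible, with leading weight
$$\textstyle\sum_{i<j}\delta_i\delta_j+(2c-\frac12)\sum_j\delta_j=-\frac n2-\kappa(c).$$
Dividing by it proves the last claim for the coefficients of $\prod H(z_j)^{\delta_j}$. As $n$ varies, these include all products of coefficients of $H$, which span the polynomials in the $\bar P_j$ in each weight. ∎

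## 3. Proof of Theorem 1

Let $\Theta(u)$ be the odd theta function with nome $q=Q^2$ and multiplicative variable $\zeta=e^u$, normalized by $\Theta'(0)=1$. Give the $j$-th derivative of $Z=\Theta'/\Theta$ weight $j+1$. We use the following result.

**Constant term theorem** [GM, §5.2]. *Take a polynomial of weight $\le K$ in quasimodular forms for $\Gamma(2)$ and in $Z$ and its derivatives at $\zeta_i\zeta_j^{\pm1}$ $(i\ne j)$, $\pm\zeta_i$ and $\pm Q\zeta_i$. Its constant term on $1>|\zeta_1|>\dots>|\zeta_k|>|Q|$ is quasimodular for $\Gamma(2)$ of mixed weight $\le K$.*

By the duplication formula for $Z$, the argument $\zeta_i^2$ is allowed too.

**Reduction.** Take variables with $t_j^2=0$, and give $t_j$ weight $-p_j-1$. Count all covers, transitive or not, with the factor $\exp\sum t_jS_{p_j}(\sigma_{i_j})$. This factor is multiplicative over components. Dividing by the series of the empty profile removes the components without labelled cycles. Möbius inversion over set partitions of the labelled cycles then gives the transitive count. So it suffices to show that the quotient is quasimodular of weight $\le\operatorname{wt}\Pi$.

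By Lemmas 1 and 2, the quotient is a finite linear combination of terms
$$\frac{\langle R'B,\ \mathcal D_kP_{j_k}\mathcal D_{k-1}\cdots P_{j_1}\mathcal D_0\,RB\rangle}{\langle B,\mathcal DB\rangle},\qquad\mathcal D=\mathcal D_k\cdots\mathcal D_0.\tag{10}$$
Here $R,R'$ are monomials in the $a_j^\pm$, and the total weight of $R$, $R'$ and the $P_{j_i}$ is at most $\operatorname{wt}\Pi$. Each $\mathcal D_i$ is $Q^{S_1/(k+1)}$ times some of the $e^{t_jS_{p_j}}$. We have taken $0<Q<1$ and spread $Q^{S_1}$ evenly, which is allowed because $S_1$ commutes with every $P_j$.

**Wick's rule.** The $\mathcal D_i$ rescale power sums. Let $\rho_\ell$ and $\beta_{i,\ell}$ be the factors by which $\mathcal D$ and $\mathcal D_{i-1}\cdots\mathcal D_0$ rescale the $\ell$-th one. Move all the $\mathcal D_i$ to the left. This multiplies $\alpha_{\pm\ell}$ by $\beta_{i,\ell}^{\pm1}$ inside $P_{j_i}$, and multiplies $\alpha_\ell$ by $\rho_\ell$ inside the adjoint of $R'$.

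Put $\langle O\rangle=\langle B,\mathcal DOB\rangle/\langle B,\mathcal DB\rangle$. Since $\alpha_\ell B=\alpha_{-\ell}B$, we have
$$\langle O(\alpha_\ell-\alpha_{-\ell})\rangle=0=\langle(\alpha_{-\ell}-\rho_\ell^2\alpha_\ell)O\rangle.$$
Hence Wick's rule holds, with contractions
$$\langle\alpha_\ell\alpha_{\pm\ell}\rangle=\frac\ell{1-\rho_\ell^2},\qquad\langle\alpha_{-\ell}\alpha_{\pm\ell}\rangle=\frac{\ell\rho_\ell^2}{1-\rho_\ell^2}\qquad(\ell>0).\tag{11}$$

Write $P_{j_i}$ by (4) with variable $y_i$, $|y_i|=1$, and put $\chi_{i,\ell}=\beta_{i,\ell}y_i^{-\ell}$. By (11), the contraction of two fields of total weight $K\ge2$ is a linear combination of series
$$\sum_{\ell>0}\ell^{K-1}\frac{\chi_\ell+(-1)^K\rho_\ell^2/\chi_\ell}{1-\rho_\ell^2},\tag{12}$$
where $\chi_\ell$ is:

* $\chi_{i,\ell}\chi_{i',\ell}^{\pm1}$ with $i\ge i'$, for two $J$-fields;
* $(\pm1)^\ell\chi_{i,\ell}$ or $(\pm1)^\ell\rho_\ell\chi_{i,\ell}$, for a $J$-field and a factor of $R$ or $R'$;
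* $(\pm1)^\ell$ or $(\pm1)^\ell\rho_\ell$, for two factors taken from $R$ and $R'$.

Whenever $\chi_\ell=(\pm1)^\ell$, one subtracts $\ell^{K-1}\chi_\ell$ from each summand of (12).

**The contractions are quasi-elliptic.** Write $\chi_\ell=\zeta^\ell\exp\sum c_jt_j\ell^{p_j}$ with integers $c_j$. For $I\subset\{1,\dots,e\}$ put $a=K-1+\sum_{j\in I}p_j$. Our hypothesis on the $p_j$ gives $a\ge0$. The coefficient of $\prod_{j\in I}t_j$ in (12) is
$$\sum_{\ell>0}\ell^a\Big[\sum_{m\ge0}\prod_{j\in I}(2m+c_j)\,\zeta^\ell q^{\ell m}+(-1)^K\sum_{m\ge1}\prod_{j\in I}(2m-c_j)\,\zeta^{-\ell}q^{\ell m}\Big].$$
Since the $p_j$ are odd, this is a linear combination, with $b\le|I|$, of
$$E_{a,b}=\sum_{\ell>0}\ell^a\Big[\sum_{m\ge0}m^b\zeta^\ell q^{\ell m}-(-1)^{a+b}\sum_{m\ge1}m^b\zeta^{-\ell}q^{\ell m}\Big].$$
Kronecker's identity reads
$$\frac{\Theta(u+v)}{\Theta(u)\Theta(v)}=\tfrac12\coth\tfrac u2+\tfrac12\coth\tfrac v2-\sum_{\ell,m\ge1}(e^{\ell u+mv}-e^{-\ell u-mv})q^{\ell m}.$$
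Take the coefficient of $v^b$ and differentiate $a$ times in $u$. This shows that $E_{a,b}$ is a polynomial in $Z$, its derivatives and Eisenstein series, of weight at most
$$a+b+1\le K+\sum_{j\in I}(p_j+1).$$

For the constant arguments $\zeta=\pm1$ (with the term $m=0$ removed) and $\zeta=\pm Q$, we get combinations of the series $\sum_{\ell,m\ge1}\ell^am^{b'}Q^{j\ell m}$, with $j\in\{1,2,4\}$, $b'\le b$ and $a+b'$ odd. Up to additive constants these are derivatives of Eisenstein series for $\Gamma(2)$, of weight $a+b'+1$.

The constant term theorem now proves the assertion for $\Gamma(2)$. If $|\nu^1|$ is even, then $D$ is even. So (1) is invariant under $\tau\mapsto\tau+1$, which together with $\Gamma(2)$ generates $\Gamma_0(2)$.

**Sharpness.** Take $r=0$ and $\nu^j=(1)$ for all $j$. Two involutions with one fixed point each have exactly one orbit that is a path, and their product is a single odd cycle on it. Hence $B_{(1),(1)}=\sum_{\ell\text{ odd}}\alpha_{-\ell}B$. By parity, the four labelled points lie in one component.

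By (11), the transitive count weighted by $e^{tS_{-1}}$ is $\sum_{\ell,m\text{ odd}}\ell\,e^{tm/\ell}Q^{\ell m}$. In its second derivative at $t=0$, the coefficient of $Q^p$ is $p^2+1/p$ for every odd prime $p$. Quasimodular forms for $\Gamma(2)$ with rational coefficients have bounded denominators, so this series is not quasimodular. ∎

## 4. Proof of Theorem 2

Let $Q=e^{-h}$, $t^2=0$, $\theta=\pi^2t/6$ and $\mathcal D=Q^{S_1}e^{tS_{-1}}$. Put
$$\Lambda_+(z)=\log\frac{\pi z/2}{\sin(\pi z/2)}+\frac{\theta z^2}2,\qquad\Lambda_-(z)=-\frac{\theta z^2}4.$$

**Lemma 3.** *Let $O$ be a monomial of weight $d$ in the $P_k$ and $a_k^\pm$, with the $P_k$ on the left. Then $h^d\langle O\rangle$ converges as $h\downarrow0$. The limit is obtained by replacing $P_k$ with $w_{k+1}$ and treating the $a_k^\pm$ as centred Gaussian variables with*
$$\operatorname{Cov}\big(\Phi(\epsilon e^{-u}),\Phi(\epsilon'e^{-v})\big)=\Lambda_{\epsilon\epsilon'}(u+v)-\Lambda_{\epsilon\epsilon'}(u-v).$$

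*Proof.* Expand as in Section 3, with $Q^{S_1}$ spread evenly. Fix a pairing and the signs of all modes. We get a sum over one integer $\ell\ge1$ for each pair, subject to one homogeneous linear equation for each factor $P_k$.

A pair of weight $K$ contributes $O(h^{-1}\ell^{K-2}e^{-\eta h\ell})$, for a fixed $\eta>0$. The sum of this bound over $\ell$ is $O(h^{-K})$, and its supremum is $O(h^{1-K})$. In the coefficient of $t$, one pair is differentiated and contributes $O(h^{-2}\ell^{K-4}e^{-\eta h\ell})$ instead. This also has sum $O(h^{-K})$.

A nontrivial equation with a positive solution involves at least two pairs. It therefore determines the mode of an undifferentiated pair from the other modes. Such terms are $O(h^{1-d})$. In the remaining terms, the fields of each $P_k$ are paired among themselves as $\alpha_{-\ell}\alpha_\ell$.

By (4), (11) and the identity $\varsigma(2u)\varsigma(2v)=\varsigma(u+v)^2-\varsigma(u-v)^2$, it remains to prove, coefficientwise in $z$, that
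$$\sum_{\ell>0}\epsilon^\ell\,\frac{\varsigma(\ell hz)^2}\ell\,\frac{\rho_\ell^2}{1-\rho_\ell^2}\longrightarrow\Lambda_\epsilon(z),\qquad\rho_\ell=e^{-h\ell+t/\ell}.$$
At $t=0$ this follows from the Riemann sums
$$h^{2k}\sum_\ell\frac{\ell^{2k-1}}{e^{2h\ell}-1}\to\frac{(2k-1)!\,\zeta(2k)}{4^k},$$
whose alternating versions tend to 0. The coefficient of $tz^2$ tends to $\frac12\sum\epsilon^\ell/\ell^2$, which is $\pi^2/12$ or $-\pi^2/24$. The coefficients of $tz^{2k}$ for $k\ge2$ are $O(h)$. ∎

**Step 1: a product of Pfaffians.** From now on $w(z)=z\exp(-\sum w_lz^{-l})$. Apply Lemma 3 to the top-weight part of (9) with $c=0$. The factor $(\xi_i-\xi_j)/(1-\xi_i\xi_j)$ combines with the Gaussian covariance at $\theta=0$ to give
$$\phi_{ij}=\epsilon_i\,\frac{\sin\frac\pi2(u_j-u_i)}{\sin\frac\pi2(u_j+u_i)}\quad\text{if }\epsilon_i=\epsilon_j,\qquad\phi_{ij}=\epsilon_i\quad\text{if }\epsilon_i\ne\epsilon_j.$$
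The factor $(2\sinh u_j)^{-1/2}$, the variance and the constant in $\varpi_{\delta_j}$ give $\pi/(2\sqrt{\sin\pi u_j})$. The $\theta$-dependent part of the covariance gives
$$1+\theta(U_+^2+U_-^2-U_+U_-),\qquad U_\pm=\sum_{\epsilon_j=\pm1}u_j.$$

Schur's identity $\operatorname{Pf}\frac{y_j-y_i}{y_j+y_i}=\prod_{i<j}\frac{y_j-y_i}{y_j+y_i}$, with $y_j=(\eta\tan\frac{\pi u_j}2)^{\epsilon_j}$ and $\eta\to0$, shows that $\prod_{i<j}\phi_{ij}=\operatorname{Pf}\phi$. By Cauchy's identity, $\operatorname{Pf}[\mathbf 1_{\delta_i\ne\delta_j}/(z_i-z_j)]$ equals $\prod_{i<j}(z_i-z_j)^{\delta_i\delta_j}$ if $\sum\delta_j=0$. It vanishes otherwise.

Define $V_\nu(s_+,s_-)$ to be
$$\operatorname{Res}\prod_jw(z_j)^{\nu_j/2}\sum_{\delta,\epsilon\in\{\pm1\}^n}\operatorname{Pf}\Big[\frac{\mathbf 1_{\delta_i\ne\delta_j}}{z_i-z_j}\Big]\ \mathcal L\Big(\operatorname{Pf}\phi\ \prod_j\frac{\pi\,\epsilon_j^{(1-\delta_j)/2}e^{-s_{\epsilon_j}u_j}}{2\sqrt{\sin\pi u_j}}\Big).\tag{13}$$
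Writing $\partial_\pm=\partial/\partial s_\pm$, we obtain from (8)
$$\lim h^{|\nu|/2}\langle g_{\nu,0}\rangle=\big(1+\theta(\partial_+^2+\partial_-^2-\partial_+\partial_-)\big)V_\nu\Big|_{s_\pm=0}.\tag{14}$$

Take variables with $\mathsf t_i^2=0$, and put $\mathsf t_I=\prod_{i\in I}\mathsf t_i$ and $V=\sum_{|I|\text{ even}}V_{\nu_I}\mathsf t_I$. By Lemma 1 and the exponential formula, $\prod\nu_i\cdot(N_\nu+tC_\nu)$ is the coefficient of $\mathsf t_1\cdots\mathsf t_n$ in $\log\sum_I\langle g_{\nu_I,0}\rangle\mathsf t_I$. So we need $\log V$.

**Step 2: summing over $\delta$ first.** By multilinearity, the first Pfaffian in (13), together with the signs $\epsilon_j^{(1-\delta_j)/2}$, sums to $\operatorname{Pf}[(\epsilon_i+\epsilon_j)/(z_i-z_j)]$. This vanishes unless both sets $\{j:\epsilon_j=\pm1\}$ have even size. In that case it factors over the two sets, with a shuffle sign.

The shuffle sign cancels against the product of the $\phi_{ij}$ with $\epsilon_i\ne\epsilon_j$. If $2k$ of the $\epsilon_j$ are negative, the remaining signs give $(-1)^k(-1)^{k(2k-1)}=1$. Hence $V(s_+,s_-)=\mathcal Z(s_+)\mathcal Z(s_-)$ for a single series $\mathcal Z$.

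Put $\mathcal F(s)=\log V(s,s)=2\log\mathcal Z(s)$. The logarithm of the generating series of (14) is then
$$\mathcal F(0)+\theta\big(\mathcal F''(0)+\tfrac14\mathcal F'(0)^2\big).\tag{15}$$
Note that $\mathcal F$ itself depends on $\theta$ through $w$.

**Step 3: summing over $\epsilon$ first.** Let $s_+=s_-=s$. The sum over $\epsilon$ and the operator $\mathcal L$ can be taken inside the second Pfaffian. Entries with $\delta_i=\delta_j$ sum to zero. For $\delta_i=1$, $\delta_j=-1$ the entry is
$$-\pi\,\mathcal L\Big(\sqrt{\frac{u_i}{u_j}}\Big(\frac1{u_i+u_j}-T(-u_i,-u_j)\Big)\Big)=-\sqrt{\frac{z_j}{z_i}}\,K(z_i,z_j),$$
where
$$K(z,z')=\frac1{z'-z}+\sum_{a,b\ge0}A_{ab}\,z^{-a-1}z'^{-b-1}.$$
The equality follows termwise from $\Gamma(\frac12+k)\Gamma(\frac12-k)=(-1)^k\pi$, in either order of expansion.

Both Pfaffians are now determinants. Summing over splittings $I\sqcup J$ with $|I|=|J|$,
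$$V_\nu(s,s)=\operatorname{Res}\prod_j\frac{w(z_j)^{\nu_j/2}}{\sqrt{z_j}}\sum_{I\sqcup J}\ \prod_{j\in J}z_j\ \det\Big[\frac1{z_j-z_i}\Big]_{I\times J}\det\big[K(z_i,z_j)\big]_{I\times J}.$$
Put $z_j=x_j^2$ and
$$\hat K_{ij}=\frac{\mathbf 1_{i\ne j}}{x_j-x_i}+\sum_{a,b} A_{ab}\,x_i^{-2a-2}x_j^{-2b-1}.$$
Off the diagonal, $\hat K_{ij}=x_jK(z_i,z_j)+x_i/(z_j-z_i)$. The diagonal entries are odd functions. In a term of $\det\hat K$ that is even in every variable, the rows using the first summand form a set $I$ and are matched with the columns in its complement $J$. So this even part is exactly the sum over $I\sqcup J$ above. Since $f_k(x)=w(x^2)^{k/2}$ is odd,
$$V_\nu(s,s)=\operatorname{Res}_x\ \prod_jf_{\nu_j}(x_j)\ \det\hat K.\tag{16}$$

**Step 4: taking the logarithm.** For any matrix $(c_{kl})$, let $\Omega=\sum_\lambda\det[c_{k_il_j}]\,v_\lambda$, where $(k_1,k_2,\dots|\,l_1,l_2,\dots)$ are the Frobenius coordinates of $\lambda$. Put $\alpha(x)=\sum_{k\ne0}\alpha_kx^{-k-1}$. The fermionic Wick theorem (see [AZ]) gives
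$$\langle1,\alpha(x_1)\cdots\alpha(x_n)\Omega\rangle=\det\Big[\frac{\mathbf 1_{i\ne j}}{x_j-x_i}+\sum_{k,l\ge0}(-1)^lc_{kl}\,x_i^{-k-1}x_j^{-l-1}\Big].$$
Take $c_{2a+1,2b}=A_{ab}$ and all other entries zero. With $\hat f_j=\sum_k([x^k]f_{\nu_j})\,\alpha_k$, formula (16) becomes
$$V(s,s)=\langle1,e^{\mathsf t_1\hat f_1}\cdots e^{\mathsf t_n\hat f_n}\Omega\rangle.$$

Moving the negative modes to the left produces the exponential of a quadratic form in the $\mathsf t_i$. Its coefficients are the first term of (3).

What remains is the specialization of $\Omega$ under which the complete symmetric functions have generating series $e^{F(x)}$, where $F=\sum\mathsf t_iF_{\nu_i}$. Since $F$ is odd, the hook Schur functions specialize by
$$\sum_{k,l} v_{(k|l)}x^ky^l\mapsto\frac{e^{F(x)+F(y)}-1}{x+y}.$$
By the Giambelli and Cauchy–Binet formulas, $\Omega$ specializes to $\det(1+A\sum_I\mathsf t_IG_I)$. Taking logarithms gives $\mathcal F(s)=\sum_IX_{\nu_I}\mathsf t_I$.

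By (15), $h^d\prod\nu_i\cdot(N_\nu+tC_\nu)$ tends to $X_\nu+\frac{\pi^2t}6Y_\nu$, with $X_\nu,Y_\nu$ evaluated at $s=\theta=0$. Since $N_D,C_D\ge0$, Karamata's Tauberian theorem and (2) give the formulas for the volume and for $c_{\rm area}$. ∎

## 5. Proof of Theorem 3

We may assume $\frac13\le\beta<\frac12$. Constants $C$ depend only on $\beta$ and may change from line to line. All quantities are evaluated at $s=\theta=0$.

**Lemma 4.** *For $0\le j\le2$,*
$$|\partial_s^jA_{ab}|\le C\,a!\,b!\,\min\Big\{(b+1)^C,\ \frac{(a+1)^C}{b+1}\Big\}.$$
*For even $d$ and $j\in\{0,2\}$, we have $\partial_s^jA_{d-1,0}=\frac2\pi(d-1)!\,(1+O(1/d))$.*

*Proof.* For $j\ge1$ we have $\partial_s^jT=(u+v)^jT+(u+v)^{j-1}$, so it suffices to bound the coefficients of $T$.

Put $\varepsilon=1/(2b+4)$ and fix $|v|=1-2\varepsilon$. As a function of $u$, $T$ is holomorphic on the disc $|u|\le1+\varepsilon$ slit along $\pm[1,1+\varepsilon]$. There it satisfies
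$$|T|\le C\varepsilon^{-2}|1-u^2|^{-1/2}.$$
This is immediate where $|u+v|\ge\varepsilon$, and follows from the maximum principle on the remaining small disc.

Cauchy's formula on the boundary of the slit disc gives $|[u^av^b]T|\le C(b+1)^3(a+1)^{-1/2}$. The same argument applies with the roles of $u$ and $v$ exchanged. Now use $(\frac12)_{a+1}\le Ca!\sqrt{a+1}$ and $(\frac12)_b\le Cb!/\sqrt{b+1}$.

Finally,
$$\partial_s^jA_{d-1,0}=(\tfrac12)_d\,[u^{d-j}]\sqrt{\pi u/\sin\pi u}.$$
Near $u=\pm1$ the square root is $(1\mp u)^{-1/2}$ times a holomorphic function with value 1. For even $d-j$, Darboux's method gives the coefficient $2(\pi d)^{-1/2}(1+O(1/d))$. Stirling's formula completes the proof. ∎

Let $X^0_\nu,Y^0_\nu$ be obtained from $X_\nu,Y_\nu$ by replacing every $f_k$ with $x^k$.

**Lemma 5.** *Let $\nu$ be any list of odd positive integers with $d=|\nu|/2$ an even integer. Put $\eta=(1+n_1)/\sqrt d$ and $E=\max(0,n_1-2d^\beta)$. Then*
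$$|X_\nu^0|+|Y^0_\nu|\le C\,(d-1)!\,(2d)^{2E/3}.$$
*If $E=0$, then $X^0_\nu$ and $Y_\nu^0$ both equal $\frac2\pi(d-1)!\,(1+O(\eta^2))$.*

*Proof.* We may take $d$ large. Expand the traces and derivatives. A term is indexed by an ordered partition $(I_1,\dots,I_m)$ and a vector $k=(k_1,\dots,k_{2m})=(a_1,b_1,\dots,a_m,b_m)$. It equals $\prod_j(G_{I_j})_{b_ja_j}$ times a sum of $O(m^2)$ products of entries of $A,\partial_sA,\partial_s^2A$, with bounded coefficients. Each $k_i$ occurs once as an index in each such product.

By homogeneity, $|\nu_{I_j}|=2(a_j+b_j+1)$. So the numbers $\kappa_i=k_i+\frac12$ sum to $d$. Let $\kappa_*$ be a largest one, and put $R=d-\kappa_*$. All other $\kappa_i$ are at most $d/2$. Put $\varepsilon=\frac12-\beta$ and $R_0=3/(2\varepsilon)$.

*Terms with $R\ge R_0$.* For all real $x,y>0$,
$$|(G_I)_{ba}|\le\frac{2(1+\min(a,b))}{x^{2a+1}y^{2b+1}}\prod_{i\in I}(x^{\nu_i}+y^{\nu_i}).$$
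To see this, divide one factor $x^{\nu_i}+y^{\nu_i}$ by $x+y$. At most $\min(2a+2,2b+1)$ of the resulting monomials contribute to the coefficient. Each of them is at most $(x^{\nu_i}+y^{\nu_i})/y$.

Use the value $y_i=(\kappa_i/d)^\beta$ for the variable attached to $k_i$, and sum over the ordered partitions. The products above then sum to at most $\prod_{j=1}^n\sum_iy_i^{\nu_j}$.

Factors with $\nu_j\ge3$ are at most 1, since $3\beta\ge1$. For the poles, use both $\sum y_i\le\exp\sum_{i\ne*}y_i$ and $\sum y_i\le(2m)^{1-\beta}\le(2d)^{2/3}$. This gives
$$\Big(\sum_iy_i\Big)^{n_1}\le(2d)^{2E/3}\prod_{i\ne*}e^{2\kappa_i^\beta}.$$

Stirling's formula gives $\prod k_i!\le C^m(d-1)!\sqrt d\,\prod(\kappa_i/d)^{\kappa_i}$. The polynomial factor in Lemma 4 can always be charged to an index other than $*$. So all terms with a given $k$ contribute at most
$$(d-1)!\,\sqrt d\,(2d)^{2E/3}\prod_{i\ne*}C\kappa_i^Ce^{2\kappa_i^\beta}(\kappa_i/d)^{2\varepsilon\kappa_i}.$$

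Split the last power into two equal factors. The first satisfies
$$\prod_{i\ne*}(\kappa_i/d)^{\varepsilon\kappa_i}\le\min(R/d,\tfrac12)^{\varepsilon R}\le Cd^{-3/2}.$$
For the second, dominated convergence shows that the sum over half-integers
$$\sum_{1/2\le\kappa\le d/2}C\kappa^Ce^{2\kappa^\beta}(\kappa/d)^{\varepsilon\kappa}$$
tends to 0 as $d\to\infty$. Hence the sum over $m$, over the position of $*$ and over the other $\kappa_i$ is bounded. The terms with $R\ge R_0$ therefore total $O\big((d-1)!\,(2d)^{2E/3}/d\big)$.

*Terms with $R<R_0$.* There are boundedly many such vectors $k$. Write $k_*=d-1-e$, with $e\ge0$ bounded. By Lemma 4 the $A$-factors are $O((d-1)!\,d^{-e})$, with a further factor $1/d$ if $k_*$ is a $b$-index.

In the block containing $k_*$, expand $1/(x+y)$ in the variable attached to the small index. Then $|(G_I)_{ba}|$ is at most the number of subsets of $I$ whose parts sum to at most $2b$ (if $k_*=a$) or $2a+1$ (if $k_*=b$). Adjoin all the other blocks to this subset. The union has sum at most $j$, where $j=2e$ or $j=2e+1$ respectively, and each union arises boundedly many times.

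Sorting by the number $l$ of parts $\ge3$, the number of subsets with sum at most $j$ is at most
$$\sum_{l\le j/3}n^l(1+n_1)^{j-3l}\le Cd^{j/2}\sum_{l\le j/3}\eta^{j-2l}.$$
Here we used $n\le2d$ and $d^{-1/2}\le\eta$.

If $j=2e>0$, then $j-2l\ge2$. If $j=2e+1$, then $j-2l\ge1$ and a factor $d^{-1/2}\le\eta$ is left over. In both cases the contribution is $O\big((d-1)!\,\eta^2(1+\eta)^C\big)$. Since $\eta\le3+E$, this is within both claimed bounds.

The only remaining case is $m=1$, $(a_1,b_1)=(d-1,0)$. There $(G_{I_1})_{0,d-1}=1$, and Lemma 4 gives the main term. ∎

*Proof of Theorem 3.* Since $g\le d$, we have $n_1\le d^\beta$. By Theorem 2 and Lemma 5, it suffices to show that $X_\nu-X^0_\nu$ and $Y_\nu-Y_\nu^0$ are $O((d-1)!/d)$.

The nearest singularities of the generating function of the $w_l$ are simple poles at $\pm2$. Therefore
$$|w_l|+|\partial_\theta w_l|\le C(l-1)!\,2^{-l}.$$

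Set aside the first term of (3). The rest is multilinear in the $F_{\nu_i}$, so it equals
$$\sum_{r\ge0}\frac{(-1)^r}{r!}\sum_{i_1,\dots,i_r}\ \sum_{l_1,\dots,l_r}\ \prod_{j=1}^r\frac{\nu_{i_j}w_{l_j}}2\cdot X^0_{\nu'}.$$
Here the $l_j\ge2$ are even, and $\nu'$ is obtained by lowering the part $\nu_{i_j}$ by $2l_j$ for each $j$. Terms with a negative part are omitted. The same expansion, with $Y^0_{\nu'}$, gives $Y_\nu-\partial_\theta X_\nu$. The derivative $\partial_\theta$ acts on one of the $r$ factors $w_{l_j}$.

Let $r\ge1$, $L=\sum l_j$ and $d'=d-L\ge1$. The list $\nu'$ has at most $d^\beta+r$ poles. Since $2d'^\beta\ge1+d^\beta-Ld^{\beta-1}$, its value of $E$ is at most $r-1+Ld^{\beta-1}$. For large $d$, Lemma 5 gives
$$|X^0_{\nu'}|+|Y^0_{\nu'}|\le C(d'-1)!\,(2d)^{2(r-1)/3}(3/2)^L.$$
Stirling's formula and $d/d'\le\prod(1+l_j)$ give
$$(d'-1)!\prod_j(l_j-1)!\le C^r(d-1)!\prod_j(l_j/d)^{l_j}.$$
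Also $\sum_i\nu_i/2=d$ and $\sum_{l=2}^d(3l/4d)^l=O(d^{-2})$. So the terms with $r\ge1$ contribute at most
$$C(d-1)!\,d^{-2/3}\sum_{r\ge1}\frac r{r!}\Big(Cd^{5/3}\sum_{l=2}^d\Big(\frac{3l}{4d}\Big)^l\Big)^r=O\Big(\frac{(d-1)!}d\Big).$$

The first term of (3) has a similar expansion, with $L=d$ and with $X^0_{\nu'}$ replaced by a number of size at most $2d$. Now $\prod(l_j-1)!\le C^r\sqrt d\,(d-1)!\prod(l_j/d)^{l_j}$. Writing $2^{-d}=(2/3)^d(3/4)^d$, the same summation bounds this term and its $\theta$-derivative by $O\big((d-1)!\,d^{3/2}(2/3)^d\big)$. This proves both estimates for the whole stratum.

By [L], an odd stratum of genus $g\ge5$ is connected unless it has the form $\mathcal Q(k,k,l,l)$. In that case it has one hyperelliptic and one non-hyperelliptic component. The explicit formulas in [G1] show that the hyperelliptic component has volume $O(C^d/d!)$ and $c_{\rm area}=O(d)$. Removing it does not affect either estimate. ∎
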